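\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newcommand{\nc}{\newcommand}
\nc{\CC}{{\mathbb{C}}}\nc{\ZZ}{{\mathbb{Z}}}\nc{\PP}{{\mathbb{P}}}\nc{\bA}{{\mathbb{A}}}
\nc{\cA}{{\mathcal{A}}}\nc{\cC}{{\mathcal{C}}}\nc{\cD}{{\mathcal{D}}}\nc{\cK}{{\mathcal{K}}}
\nc{\cN}{{\mathcal{N}}}\nc{\cO}{{\mathcal{O}}}\nc{\cP}{{\mathcal{P}}}\nc{\cS}{{\mathcal{S}}}
\nc{\cT}{{\mathcal{T}}}\nc{\fC}{{\mathfrak{C}}}\nc{\sH}{{\mathsf{H}}}\nc{\sY}{{\mathsf{Y}}}
\nc{\sP}{{\mathsf{P}}}\nc{\sQ}{{\mathsf{Q}}}\nc{\op}{{\mathrm{op}}}
\nc{\Db}{\mathrm{D}^{\mathrm{b}}}\nc{\Dperf}{\mathrm{D}^{\mathrm{perf}}}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\RHom}{RHom}\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\REnd}{REnd}\DeclareMathOperator{\Ext}{Ext}\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\MF}{MF}\DeclareMathOperator{\HH}{HH}\DeclareMathOperator{\Spec}{Spec}
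\DeclareMathOperator{\Proj}{Proj}\DeclareMathOperator{\Cone}{Cone}\DeclareMathOperator{\Fib}{Fib}
\DeclareMathOperator{\Sym}{Sym}\DeclareMathOperator{\Res}{Res}\DeclareMathOperator{\adj}{adj}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\title{Good reduction of K3 categories of cubic fourfolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a N\'eron--Ogg--Shafarevich criterion for the K3 categories of complex cubic fourfolds: in a one-parameter degeneration they have a smooth and proper limit after a finite base change if and only if the monodromy is finite, and the limit can then be chosen to be a K3 category. In particular, these categories extend across the divisor~$\fC_2$ of the period space, which solves a problem posed by Kuznetsov. At a general point of~$\fC_2$ the limit is the derived category of a K3 surface of degree~2. The extension is given by an explicit Landau--Ginzburg model over a generic Clifford algebra. The remaining degenerations are treated by gluing Brieskorn's simultaneous resolutions into categories of matrix factorizations.
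\end{abstract}

\maketitle

\section{Introduction}

Let $(B,o)$ be a smooth pointed complex curve, set $B^o = B \setminus \{o\}$, and let $X \to B^o$ be a family of smooth cubic fourfolds. Every fiber has a semiorthogonal decomposition
\begin{equation*}
\Db(X_b) = \langle \cA_{X_b}, \cO, \cO(1), \cO(2) \rangle .
\end{equation*}
Its first component is a {\sf K3 category}, that is, a smooth and proper category with Serre functor~$[2]$ and with the Hochschild homology of a K3 surface~\cite{K10}. These components form a smooth and proper $B^o$-linear category~$\cA_X$. We want to know when it can be completed over the puncture.

\begin{definition}
A {\sf smooth extension} of~$\cA_X$ is a smooth and proper $B$-linear category~$\cD$ with a $B^o$-linear equivalence $\cD_{B^o} \simeq \cA_X$. We say that~$\cA_X$ has {\sf good reduction} if it has a smooth extension whose central fiber~$\cD_o$ is a K3 category.
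\end{definition}

For K3 surfaces the answer is classical. A degeneration with finite monodromy has a smooth filling after a finite base change~\cite{Kul,PP}. For cubic fourfolds themselves this is false. By theorems of Voisin, Laza and Looijenga~\cite{Voi,Laz,Loo} their moduli space is the complement of two divisors~$\fC_2$ and~$\fC_6$ in the period space~$\fC$, and a degeneration has finite monodromy whenever its periods converge in~$\fC$. Kuznetsov discovered that the K3 categories behave better than the cubics.

\begin{example}[\cite{K22}]
A general point of~$\fC_6$ is the period of a cubic with one node. For a suitable smoothing of this cubic, a simultaneous categorical resolution of the node shows that~$\cA_X$ has good reduction. The central fiber is the derived category of a K3 surface of degree~6.
\end{example}

Kuznetsov asked in the same paper for smooth extensions in more general situations, and specifically across~$\fC_2$. There the difficulty is of a different kind. Write points of~$\PP^5$ as symmetric $3 \times 3$ matrices~$a$. The divisor~$\fC_2$ arises from degenerations to the single cubic $\det(a) = 0$, which is singular along the Veronese surface of matrices $xx^T$. By~\cite[\S4.4]{Has} the limit Hodge structure depends on the direction of the degeneration and comes from a K3 surface of degree~2. So the limit category cannot be obtained by resolving the limit cubic. Our first result solves this problem.

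\begin{theorem}
\label{thm:c2}
For $t \in \CC$ and a cubic form~$G(a)$ consider
\begin{equation*}
X_{t,G} = \{\det(a) = t^2G(a)\} \subset \PP^5,
\qquad
S_G = \{y^2 + G(xx^T) = 0\} \subset \PP(1,1,1,3).
\end{equation*}
Let~$U$ be the set of pairs~$(t,G)$ such that either $t \ne 0$ and~$X_{t,G}$ is a smooth cubic fourfold, or $t = 0$ and~$S_G$ is smooth. Then~$U$ is open, and there is a smooth and proper $U$-linear category which over $t \ne 0$ is the family of K3 categories~$\cA_{X_{t,G}}$, and whose fiber over~$(0,G)$ is~$\Db(S_G)$.
\end{theorem}

Our main result covers every degeneration, including those whose limit periods lie in the deepest strata of~$\fC_2 \cup \fC_6$.

\begin{theorem}
\label{thm:main}
For a family $X \to B^o$ of smooth cubic fourfolds the following are equivalent:
\begin{enumerate}\renewcommand{\theenumi}{\roman{enumi}}
\item the monodromy around~$o$ acts on~$H^4(X_b,\ZZ)$ with finite order;
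\item after a finite base change~$\cA_X$ has a smooth extension;
\item after a finite base change~$\cA_X$ has good reduction.
\end{enumerate}
\end{theorem}

The proof has three parts. By Orlov's theorem~\cite{O09} the category~$\cA_{X_{t,G}}$ is the category of graded matrix factorizations of $G - t^{-2}\det(a)$. In~\S\ref{sec:clifford} we remove the pole in~$t$ by a categorical Legendre transform. The Legendre dual of~$\det(a)$ is a multiple of~$\sqrt{\det(b)}$, and such a square root exists as a central element~$w$ of the Clifford algebra of the generic ternary quadratic form~$b$. For $t \ne 0$ we show that the potential above can be replaced by the noncommutative potential
\begin{equation*}
\textstyle\sum a_{ij}b_{ij} + 2tw + G(a).
\end{equation*}
This expression makes sense at $t = 0$, where it gives the double plane. Theorem~\ref{thm:c2} follows. With two more variables the same family contains the unigonal K3 surfaces of degree~2.

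At special points of~$\fC_2$, and along~$\fC_6$, the central fiber of such a family of categories is not proper: it has ADE singularities. In~\S\ref{sec:resolution} we repair it by taking a fiber product, over its singularity category, with a category built from Brieskorn's simultaneous resolution of \emph{surface} singularities. We prove that the result is smooth and proper, and that its central fiber has Serre functor~$[2]$. Finally, in~\S\ref{sec:periods} we use the period map to show that these constructions reach all degenerations with finite monodromy. We do not identify the central fiber with the derived category of a surface beyond the case of Theorem~\ref{thm:c2}.

Categorical resolutions of individual K3 categories were constructed for nodal cubics in~\cite{K10} and for cuspidal cubics in~\cite{Fie}; see also~\cite{KS} for nodes. Markman and Mehrotra~\cite{MM} deform K3 categories by a different method, based on hyperk\"ahler manifolds, which Guo and Zhang~\cite{GZ} have used to prove the derived Torelli theorem for smooth cubic fourfolds. The Clifford model was suggested by the Legendre duality of determinants~\cite{EKP} and by Hori's duality for orthogonal gauge theories~\cite{Hor}, although neither is used in the proofs. The local piece in~\S\ref{sec:resolution} is a relative singularity category in the sense of~\cite{KY,Boo}.

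\medskip
{\bf Conventions.}
We work over~$\CC$. Categories are idempotent complete pretriangulated dg categories, and functors are derived. Generation and localization are understood up to direct summands. A linear category is {\sf proper} if its morphism complexes are perfect over the base, and {\sf smooth} if its diagonal bimodule is perfect. A {\sf finite base change} is a nonconstant morphism of smooth pointed curves, so it may include shrinking~$B$.

\section{Graded matrix factorizations}
\label{sec:mf}

In this section we adapt some standard arguments for commutative rings, see~\cite{Dyc,BFK}, to algebras that are finite over their centers.

\subsection{Generation and duality}

Let~$R$ be a smooth $\CC$-algebra. A {\sf model} over~$R$ is a pair~$(A,W)$ of the following kind. The algebra $A = \bigoplus_{n \ge 0} A_n$ is graded with $A_0 = R$, it is finite and free over a central graded polynomial ring $Z = R[z_1,\dots,z_m]$, and it has a finite resolution by finitely generated free graded $A \otimes_R A^\op$-modules. The element $W \in A_3$ is central. In one place the grading will be by~$\frac12\ZZ$.

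A {\sf curved module} is a pair of graded $A$-modules with maps $E^0 \to E^1 \to E^0(3)$ whose compositions in both orders equal~$W$. It is a {\sf factorization} if both modules are finitely generated and projective. Factorizations generate an $R$-linear category~$\MF(A,W)$, in which $(3) = [2]$. Every finitely generated curved module has a finite resolution by factorizations, so it defines an object of~$\MF(A,W)$. Short exact sequences give triangles, and morphisms from a factorization to a curved module are computed by the naive complex~\cite[\S3.6]{Pos}. In particular, finitely generated graded $A/(W)$-modules are objects of~$\MF(A,W)$. We set
\begin{equation*}
\sH(E,F) = \textstyle\bigoplus_j \big(\Hom(E,F(j)) \oplus \Hom(E,F(j)[1])\big).
\end{equation*}
This is a finitely generated graded $Z$-module. The {\sf support} of~$E$ is that of~$\sH(E,E)$, and $\cP(A,W)$ denotes the subcategory of objects supported on the zero section of~$\Spec(Z)$. If $R = \CC$, then $\dim \sH(E,\CC)$ is the total rank of a minimal factorization representing~$E$.

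If~$\delta$ is a homogeneous $R$-linear derivation of~$A$, then~$\delta(W)$ acts by zero on~$\MF(A,W)$. A homotopy is obtained by applying~$\delta$ to the matrices of a factorization.

\begin{lemma}
\label{lem:gen}
Let $I \subset A$ be the ideal generated by~$W$ and by homogeneous central elements $f_1,\dots,f_k$ that act nilpotently on~$E$. Then~$E$ lies in the subcategory generated by finitely generated graded $A/I$-modules. In particular, $\cP(A,W)$ is generated by the twists of~$R$.
\end{lemma}

\begin{proof}
For large~$N$ the object~$E$ is a summand of its tensor product with the Koszul complex of $f_1^N,\dots,f_k^N,W$. This product is built from its Koszul homology. The latter consists of finitely generated curved modules killed by a power of~$I$. Filter them by powers of~$I$ and then by the kernel of the differential. For the last claim, filter a module finite over~$R$ by degree and use regularity of~$R$.
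\end{proof}

\begin{lemma}
\label{lem:dual}
Let $R = \CC$. Assume there is a $Z$-linear trace $A \to Z$ of degree~$-c$ whose bilinear form is perfect, and put $r = \sum \deg z_i - c$. Then composition and a cyclically invariant functional~$\tau$ define a perfect pairing
\begin{equation*}
\RHom(E,F) \otimes \mathrm{R}\Gamma_0\RHom(F,E(-r)[m]) \to \CC,
\end{equation*}
where~$\mathrm{R}\Gamma_0$ is local cohomology at the origin of~$\Spec(Z)$. It can be omitted if~$E$ or~$F$ is in~$\cP(A,W)$.
\end{lemma}

\begin{proof}
The complexes $\Hom_A(E,F)$ and $\Hom_A(F,E)$ consist of finite free $Z$-modules. The supertrace makes them dual to each other up to the twist by~$c$. On such complexes~$\mathrm{R}\Gamma_0$ is the tensor product with~$H^m_0(Z)[-m]$. Let~$\tau$ be the supertrace followed by the residue on~$H^m_0(Z)$, and apply graded local duality for~$Z$.
\end{proof}

We call a model over~$\CC$ {\sf 2-Calabi--Yau} if it has such a trace with $(-r)[m] = [2]$. An example is a cubic form in six commuting variables.

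\subsection{The critical locus}

Grade $A^e = A \otimes_R A^\op$ by~$\ZZ^2/(3,-3)$ and equip it with the potential $W \otimes 1 - 1 \otimes W$. Lemma~\ref{lem:gen} applies to~$A^e$ as well. External products give a fully faithful functor
\begin{equation}
\label{eq:kunneth}
\MF(A,W) \otimes_R \MF(A,W)^\op \to \MF(A^e, W \otimes 1 - 1 \otimes W),
\end{equation}
because the morphism complexes on the two sides coincide. Let~$\Delta$ be the object of the target induced from the bimodule~$A$ along the sum map $\ZZ^2/(3,-3) \to \ZZ$. It is the kernel of the identity functor and represents the diagonal bimodule. Therefore \emph{$\MF(A,W)$ is smooth over~$R$ if~$\Delta$ lies in the subcategory generated by external products}.

Let $J \subset Z$ be the annihilator of~$\sH(\Delta,\Delta)$ for the action through the first factor. The {\sf critical locus} $\Sigma \subset \Spec(Z)$ is the union of~$V(J)$ and the zero section. It is a closed cone.

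\begin{lemma}
\label{lem:crit}
The ideal~$J$ acts by zero on factorizations of~$W$ over~$A$, over its graded localizations, and over their adic completions. For a closed point~$b \in \Spec(R)$ the fiber~$\Sigma_b$ is the union of the origin and the supports of all objects of~$\MF(A_b,W_b)$.
\end{lemma}

\begin{proof}
Represent~$\Delta$ by a factorization. The isomorphism $\Delta \otimes_A E \cong E$, with completed tensor product in the complete case, proves the first claim and shows that all supports lie in~$\Sigma_b$.

Conversely, let $p \ne 0$ be a closed point that lies in no support. By Nakayama's lemma it suffices to show that $L' \otimes_A \Delta \otimes_A L$ is acyclic for all simple modules $L$, $L'$ supported on the $\CC^\times$-orbit of~$p$ on which~$W$ acts by the same scalar. If this scalar is nonzero, use the fact that $W \otimes 1$ is null-homotopic on~$\Delta$, by the Euler derivation of the first factor. Otherwise $\Delta \otimes_A L$ represents a sum of translates of~$L$. Now~$L$ is a summand of a fiber of a graded $A_b/(W_b)$-module on the orbit. The factorization of that module is contractible along the orbit by assumption, so $\Delta \otimes_A L$ is contractible.
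\end{proof}

If~$A$ is a commutative polynomial ring, $\Sigma_b$ is thus the usual critical locus of~$W_b$.

\begin{lemma}
\label{lem:isolated}
If~$\Sigma$ is the zero section, then~$\MF(A,W)$ is smooth and proper over~$R$.
\end{lemma}

\begin{proof}
All~$\sH(E,F)$ are finite over the regular ring~$R$, which gives properness. By Lemma~\ref{lem:gen} the object~$\Delta$ is generated by twists of $R = R \boxtimes R$, which gives smoothness.
\end{proof}

Equivalences can be checked at the origin, in the following sense.

\begin{lemma}
\label{lem:equiv}
Let $R = \CC$ and let $\Phi \colon \MF(A',W') \to \MF(A,W)$ be a functor, where~$A'$ is a commutative polynomial ring. Assume that
\begin{enumerate}
\item $\Phi$ is linear over a graded polynomial ring~$P$ over which both critical loci are finite;
\item $\Phi$ restricts to an equivalence $\cP(A',W') \simeq \cP(A,W)$;
\item for every~$F$ there is a curved $A'$-module~$N$, bounded below with finite-dimensional graded pieces, such that $\RHom(\Phi(-),F) \cong \RHom(-,N)$.
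\end{enumerate}
Then~$\Phi$ is an equivalence.
\end{lemma}

\begin{proof}
The module~$N$ has a minimal free model with space of generators $\CC \otimes^{\mathrm L}_{A'} N$. By self-duality of the Koszul complex this space is~$\sH(\CC,N)$ up to shift and twist. It is finite-dimensional since the objects~$\Phi(\CC(j))$ are supported at the origin. So~$\Phi$ has a right adjoint, which is also $P$-linear. Tensoring with the Koszul complex of the variables of~$P$ commutes with both functors and produces objects supported at the origin. Hence it kills the cones of the unit and the counit. These cones vanish by the graded Nakayama lemma.
\end{proof}

\section{The Clifford family}
\label{sec:clifford}

In~\S\ref{ss:clifford} we define a family of models. In~\S\ref{ss:legendre} and~\S\ref{ss:zero} we identify its members with $t \ne 0$ and with $t = 0$, and deduce Theorem~\ref{thm:c2}.

\subsection{The generic Clifford algebra}
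\label{ss:clifford}

Let $b = (b_{ij})$ be a generic symmetric $3 \times 3$ matrix. Let~$\Lambda$ be the $\CC[b]$-algebra with generators $e_1,e_2,e_3$ and relations $e_ie_j + e_je_i = 2b_{ij}$, graded by $\deg e_i = 1$. It is free of rank~8 over~$\CC[b]$. The element
\begin{equation*}
w = \tfrac16 \textstyle\sum \varepsilon_{ijk}\,e_ie_je_k
\end{equation*}
is central and $w^2 = -\det(b)$. Where $\det(b) \ne 0$, the algebra~$\Lambda$ is Azumaya over~$\CC[b,w]$. The coefficient of~$e_1e_2e_3$ is a trace $\Lambda \to \CC[b]$ of degree~$-3$ with perfect bilinear form. (Identities in~$\Lambda$ that are $\mathrm{SL}_3$-equivariant can be checked for diagonal~$b$, when the~$e_i$ anticommute.)

The algebra~$\Lambda$ is the enveloping algebra of the Lie superalgebra spanned by the~$e_i$ and the~$b_{ij}$. Its Chevalley--Eilenberg complex is the Koszul complex of the six quadrics~$x_ix_j$ in $\CC[x] = \CC[x_1,x_2,x_3]$. Let~$a$ be another generic symmetric matrix, and let~$\CC[a]$ act on~$\CC[x]$ by $a = xx^T$. The even part of~$\CC[x]$ is the Veronese ring, with Betti numbers $1,6,8,3$. The odd part is its canonical module, with Betti numbers $3,8,6,1$. Therefore
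\begin{equation}
\label{eq:36}
\dim \Ext^\bullet_\Lambda(\CC,\CC) = \dim \Tor^{\CC[a]}_\bullet(\CC[x],\CC) = 36.
\end{equation}
In particular, the minimal bimodule resolution of~$\Lambda$ is finite.

Put $P = R[a,\xi,\eta]$ with $\deg a_{ij} = \deg \xi = 1$ and $\deg\eta = 2$. Write $\langle a,b \rangle = \sum a_{ij}b_{ij} = \sum a_{ij}e_ie_j$.

\begin{definition}
A {\sf parameter} over~$R$ is a triple $u = (t,\ell,G)$, where $t \in R$, $\ell(a,\xi)$ is a fiberwise nonzero linear form, and~$G(a,\xi)$ is a cubic form. Its {\sf Clifford model} is
\begin{equation*}
A = \Lambda \otimes P,
\qquad
W_u = \langle a,b \rangle + 2tw + H,
\qquad\text{where}\quad H = G + \eta\ell .
\end{equation*}
We write $\cC_u = \MF(A,W_u)$.
\end{definition}

Here $Z = P[b]$, $m = 14$ and $r = 18$, so Clifford models over~$\CC$ are 2-Calabi--Yau. The derivatives $\partial W_u/\partial a_{ij}$ vanish on~$\Sigma$ and express~$b$ through $a,\xi,\eta$. So~$\Sigma$ embeds into~$\Spec(P)$.

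\subsection{The Legendre transform}
\label{ss:legendre}

For a vector~$v$ let~$[v]$ be the matrix with entries $\sum_k \varepsilon_{ijk}v_k$. Let~$\sY$ be the matrix with entries $\sY_{ij} = e_je_i$. Then
\begin{gather}
\label{eq:id1}
[e]\adj(a) = a[ae], \qquad \adj(a)[e] = [ae]a,\\
\label{eq:id2}
a\sY - [e][ae] = \sY a - [ae][e] = \langle a,b \rangle,\\
\label{eq:id3}
[e]\sY = \sY[e] = 2w.
\end{gather}
The identities~\eqref{eq:id1} are linear in~$e$, and are the usual transformation rule for the cross product. Contracting the two symbols~$\varepsilon$ gives $([v][v'])_{il} = v_lv'_i - \delta_{il}\sum v_kv'_k$, which implies~\eqref{eq:id2}. Finally, \eqref{eq:id3} is immediate for anticommuting~$e_i$. Consequently, the matrices
\begin{equation*}
D = a + t[e], \qquad D' = \adj(a) - t[ae] + t^2\sY
\end{equation*}
satisfy
\begin{equation}
\label{eq:det}
DD' = D'D = \det(a) + t^2\langle a,b \rangle + 2t^3w .
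\end{equation}
We first study the factorization of~$2w$ given by~\eqref{eq:id3}:
\begin{equation*}
K_0 = \big(\Lambda^3 \xrightarrow{\ [e]\ } \Lambda(1)^3 \xrightarrow{\ \sY\ } \Lambda(3)^3\big).
\end{equation*}

\begin{lemma}
\label{lem:k0}
In $\MF(\Lambda,2w)$ we have $\sH(K_0,K_0) = \CC$. Moreover, $\CC$ is a direct sum of six shifted twists of~$K_0$.
\end{lemma}

\begin{proof}
Formula~\eqref{eq:id2}, for constant matrices~$a$, gives null-homotopies for the action of all~$b_{ij}$. So~$K_0$ is supported at the origin. For~$\Lambda$ we have $(-r)[m] = (-9)[6] = [0]$, so by Lemma~\ref{lem:dual}
\begin{equation}
\label{eq:cy0}
\Hom(K_0,E)^\vee \cong \Hom(E,K_0) \qquad\text{for all } E.
\end{equation}

A morphism $K_0 \to K_0(j)$ is a pair of matrices with entries of degree~$j$. So there are none for $j < 0$, and none for $j > 0$ by~\eqref{eq:cy0}. For $j = 0$ we get constant matrices with $g_1[v] = [v]g_0$ for all $v \in \CC^3$. Applying this to~$v$ shows that~$g_0v$ is proportional to~$v$, so $g_0 = g_1$ is a scalar.

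A morphism $K_0 \to K_0(j)[1]$ is a pair of matrices of degrees $j+1$ and $j+2$. There are none for $j < -2$. For $j = -2$ we get one constant matrix annihilating every~$[v]$, and it must be zero. The duality~\eqref{eq:cy0} exchanges~$j$ with $-3-j$, so there are no odd morphisms at all. This proves the first claim.

The factorization~$K_0$ is minimal, so $\dim\sH(K_0,\CC) = 6$. Consider the evaluation morphism $K' \to \CC$, where~$K'$ is the corresponding sum of six shifted twists of~$K_0$. Its cone~$N$ satisfies $\sH(K_0,N) = 0$, hence $\sH(N,K_0) = 0$ by~\eqref{eq:cy0}. Thus $\CC \cong K' \oplus N$. Now $\dim\sH(K',\CC) = 36$, while $\dim\sH(\CC,\CC) \le 36$ by~\eqref{eq:36}. Therefore $\sH(N,\CC) = 0$ and $N = 0$.
\end{proof}

For a parameter with invertible~$t$ we set
\begin{equation*}
X_u = \{\ell = 0,\ \det(a) = t^2G\} \subset \PP^6_R .
\end{equation*}

\begin{proposition}
\label{prop:legendre}
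Assume~$t$ is invertible and put $F = H - t^{-2}\det(a)$. If $R = \CC$, there is a $P$-linear equivalence $\MF(P,F) \simeq \cC_u$. If~$X_u$ is a family of smooth cubic fourfolds over any~$R$, then the critical locus of~$W_u$ is the zero section and there is an $R$-linear equivalence $\cA_{X_u} \simeq \cC_u$.
\end{proposition}

\begin{proof}
By~\eqref{eq:det} the pair $K = (D,t^{-2}D')$ is a factorization of $W_u - F$ over~$A$. It defines a $P$-linear functor
\begin{equation*}
\Phi \colon \MF(P,F) \to \cC_u, \qquad E \mapsto K \otimes_P E .
\end{equation*}
Up to rescaling a differential by~$t$, we have $\Phi(R) = K_0 \otimes R$, regarded as a curved $A$-module through $A \to \Lambda \otimes R$. By Lemma~\ref{lem:k0} the complex $\Hom_A(K,K_0 \otimes R) = \End_\Lambda(K_0) \otimes R$ is homotopy equivalent to~$R$. Hence
\begin{equation*}
\RHom(\Phi(R),\Phi(R(j))) \cong \RHom(R,\Hom_A(K,K_0 \otimes R)(j)) \cong \RHom(R,R(j)).
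\end{equation*}
The same lemma shows that $R \in \cC_u$ is a sum of shifted twists of~$\Phi(R)$. By Lemma~\ref{lem:gen} the functor~$\Phi$ restricts to an equivalence $\cP(P,F) \simeq \cP(A,W_u)$. For $R = \CC$ we now apply Lemma~\ref{lem:equiv}, taking $N = \Hom_A(K,-)$.

If~$X_u$ is smooth, the critical locus of~$F$ is the zero section. By the case $R = \CC$ and Lemma~\ref{lem:crit}, the same holds for~$W_u$. So both categories coincide with their subcategories~$\cP$, and~$\Phi$ is an equivalence. Kn\"orrer periodicity removes the variables~$\eta$ and~$\ell$ from~$F$ and leaves the equation of~$X_u$. It remains to apply Orlov's theorem~\cite{O09}; see~\cite{BS} for its version over~$R$.
\end{proof}

\subsection{The fibers at $t = 0$}
\label{ss:zero}

Let $R = \CC$ and $t = 0$. Grade $P' = \CC[x,y,\xi,\eta]$ by~$\frac12\ZZ$, with $\deg x_i = \frac12$ and $\deg y = \frac32$. It is a $P$-algebra via $a = xx^T$. Put
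\begin{equation*}
W'_u = y^2 + H(xx^T,\xi,\eta).
\end{equation*}

\begin{proposition}
\label{prop:zero}
There is a $P$-linear equivalence $\MF(P',W'_u) \simeq \cC_u$.
\end{proposition}

\begin{proof}
Let $\tilde A = A \otimes_{\CC[a]} \CC[x] = \Lambda \otimes \CC[x,\xi,\eta]$. The homomorphism $P' \to \tilde A$ with $y \mapsto x \cdot e = \sum x_ie_i$ takes~$W'_u$ to~$W_u$, because $(x \cdot e)^2 = \langle xx^T,b \rangle$. Let~$\Psi(E)$ be the part of $\tilde A \otimes_{P'} E$ of integral degree. It is a finitely generated curved $A$-module. We check that~$\Psi$ satisfies the conditions of Lemma~\ref{lem:equiv}.

The first condition is clear. Since~$\CC[x]$ is a Gorenstein ring, finite of codimension~3 over~$\CC[a]$, duality for finite morphisms gives the third. Indeed, up to shift and twist $N = F \otimes_{\CC[a]} \CC[x]$, with~$y$ acting by~$x \cdot e$.

It remains to check the second condition. Let~$L$ be a finite-dimensional graded $P'$-module killed by~$y$ and~$H$. Resolving it by the curved module $L[y] \rightleftarrows L[y]$ with both maps equal to~$y$, we see that~$\Psi(L)$ is the integral part of
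\begin{equation}
\label{eq:psi}
\Lambda \otimes L(-\tfrac32) \rightleftarrows \Lambda \otimes L,
\qquad\text{with both maps equal to } x \cdot e .
\end{equation}
In particular $\Psi(\CC) = \Lambda = A/(a,\xi,\eta)$. The twists of this object generate~$\cP(A,W_u)$, since~$\CC$ has a finite free resolution over~$\Lambda$. In the source, the module~$\CC[y]/(y^2)$ is perfect over~$P'/(W'_u)$, so $\CC(\frac32) \cong \CC[1]$. Thus~$\cP(P',W'_u)$ is generated by the integral twists of~$\CC$. The total space of morphisms from~$\CC$ to its integral twists is half of~$\sH(\CC,\CC)$, so it has dimension $2^6/2 = 32$.

To compute~$\sH(\Lambda,\Lambda)$ we use the Koszul factorization of the sequence $(a,\xi,\eta)$. As $H \in (a,\xi,\eta)^2$, we get the Koszul complex of the~$b_{ij}$ on~$\Lambda$, tensored with an exterior algebra on two classes $\xi^\vee$, $\eta^\vee$. So~$\sH(\Lambda,\Lambda)$ has dimension $8 \cdot 4 = 32$ as well, and it is generated as an algebra by $e_1,e_2,e_3,\xi^\vee,\eta^\vee$.

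All these generators are in the image of~$\Psi$. By~\eqref{eq:psi} the extensions $\CC[\xi]/(\xi^2)$ and $\CC[\eta]/(\eta^2)$ give~$\xi^\vee$ and~$\eta^\vee$. The module $\CC[x_i]/(x_i^2)$, twisted by~$\frac12$, is taken to the cone of $e_i \colon \Lambda(-1) \to \Lambda$, so its extension class gives~$e_i$. Hence~$\Psi$ is surjective on morphisms between the generators, and bijective by the dimension count.
\end{proof}

\begin{proof}[Proof of Theorem~\textup{\ref{thm:c2}}]
Consider the Clifford model with $\ell = \xi$ over the affine space of pairs~$(t,G)$. For $t = 0$, Proposition~\ref{prop:zero} and Kn\"orrer periodicity reduce it to the potential $y^2 + G(xx^T)$. Together with Proposition~\ref{prop:legendre} and Lemma~\ref{lem:crit} this shows that~$U$ is the locus where $\Sigma_u = \{0\}$. This locus is open because~$\Sigma$ is a closed cone. Over~$U$ the category is smooth and proper by Lemma~\ref{lem:isolated}. It is generated by the twists of the base ring, so its fibers are the categories~$\cC_u$. Over $t \ne 0$ we apply Proposition~\ref{prop:legendre}. For $t = 0$ Orlov's theorem identifies the graded factorizations of $y^2 + G(xx^T)$ with~$\Db(S_G)$.
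\end{proof}

\section{Simultaneous resolution of simple singularities}
\label{sec:resolution}

For an ADE polynomial~$f$ in three variables we denote by~$\MF(f)$ the category of its ungraded factorizations over the power series ring. We view it as a 2-periodic category, linear over~$\CC[\upsilon^{\pm1}]$ with $\deg\upsilon = 2$. It has finitely many indecomposable objects.

\begin{definition}
A model~$(A,W)$ over~$\CC$ has {\sf simple singularities} if $\dim\Sigma \le 1$ and the quotient $\MF(A,W)/\cP(A,W)$ is equivalent to a finite product $\prod \MF(f_i)$ for ADE polynomials~$f_i$.
\end{definition}

\begin{example}
\label{ex:ade}
The equation of a cubic fourfold with ADE singularities is such a model. Indeed, the quotient is the singularity category of the cubic. By~\cite{O11} it is the product of the singularity categories of the completed local rings, and Kn\"orrer periodicity applies to these.
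\end{example}

\begin{theorem}
\label{thm:resolution}
Let~$(A,W)$ be a model over a smooth pointed affine curve~$(B,o)$ with $\Sigma_b = \{0\}$ for $b \ne o$. Assume that~$(A_o,W_o)$ is $2$-Calabi--Yau and has simple singularities. Then after a finite base change there is a smooth and proper $B$-linear category~$\cD$ such that $\cD_{B^o} \simeq \MF(A,W)_{B^o}$, the Serre functor of~$\cD_o$ is~$[2]$, and $\MF(A_o,W_o)$ is a localization of~$\cD_o$.
\end{theorem}

In~\S\ref{ss:local} we construct a local piece. In~\S\ref{ss:gluing} we glue it in and prove smoothness and properness, and in~\S\ref{ss:serre} we compute the Serre functor.

We fix some notation. Let $B = \Spec(R)$, assume that~$s$ generates the ideal of~$o$, and put $\hat R = \CC[[s]]$. Choose $\beta \in Z$, homogeneous of degree $3n > 0$, without zeros on $\Sigma_o \setminus \{0\}$. It acts on $\cC = \MF(A,W)$ as a natural transformation of degree~$2n$, and all~$\sH(E,F)$ are finite over~$R[\beta]$. Set
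\begin{equation*}
\cP = \cP(A,W), \qquad \cT = \cC/\cP = \MF(A[\beta^{-1}],W).
\end{equation*}
Let~$\cC_o$, $\cP_o$, $\cT_o$ be the corresponding categories of the model~$(A_o,W_o)$, so that $\cT_o \simeq \prod\MF(f_i)$.

\subsection{The local piece}
\label{ss:local}

We start with surfaces.

\begin{lemma}
\label{lem:surface}
Let~$f$ be an ADE polynomial and let~$N$ be the sum of the indecomposable objects of~$\MF(f)$. Let~$\varphi$ be a linear combination, with coefficients in~$s\hat R$, of monomials forming a basis of the Jacobian ring of~$f$. After a finite extension of~$\hat R$, the object~$N$ lifts to a factorization~$M$ of $f + \varphi$ such that~$s$ is injective on~$\Hom(M,M[1])$ and the dg algebra $\tau_{\le0}\REnd(M)$ is smooth over~$\hat R$.
\end{lemma}

\begin{proof}
Let $V = \{f + \varphi = 0\} \subset \bA^3_{\hat R}$. The monomials of~$\varphi$ have smaller weight than~$f$. So the critical scheme of $f + \varphi$ is finite over~$\hat R$ and local, and completion at the origin does not change morphisms between factorizations.

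After a finite extension there is a projective morphism $\pi \colon \tilde V \to V$ such that~$\tilde V$ is smooth over~$\hat R$ and~$\pi$ is fiberwise a minimal resolution~\cite{Bri,Slo}. By~\cite[\S3]{VdB} there is a tilting bundle $\cO \oplus \cN$ on~$\tilde V$ which is a projective generator for perverse coherent sheaves. Its endomorphism algebra~$\Xi$ is smooth over~$\hat R$ because~$\tilde V$ is. Both~$\Xi$ and $M = \pi_*\cN$ are flat over~$\hat R$ and commute with base change, by vanishing of higher cohomology. By the McKay correspondence~$M_o$ is maximal Cohen--Macaulay, it contains every nonfree indecomposable maximal Cohen--Macaulay module as a summand, and $\Xi_o = \End(\cO \oplus M_o)$. Thus~$M$ is maximal Cohen--Macaulay and defines a factorization.

The isomorphism $\Xi/s\Xi \cong \End(\cO \oplus M_o)$ factors through the injection of $\End(\cO \oplus M)/s$ into $\End(\cO \oplus M_o)$. This has two consequences. First, $\End(M) \to \End(M_o)$ is surjective, so~$s$ is injective on~$\Ext^1(M,M)$. Second, $\Xi \to \End(\cO \oplus M)$ is an isomorphism near the central fiber, and hence everywhere, since~$\pi$ is an isomorphism away from the critical scheme.

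The quotient $\Dperf(\tilde V)/\langle\cO\rangle$ of a smooth category is smooth. It is generated by~$\cN$, whose endomorphism complex in the quotient is $\Cone(M^\vee \otimes^{\mathrm L}_V M \to \End(M))$. The stable endomorphism complex of~$M$ is $\Cone(M^\vee \otimes^{\mathrm L}_V M \to \RHom_V(M,M))$. So the natural map identifies the former dg algebra with the truncation~$\tau_{\le0}$ of the latter, cf.~\cite{KY,Boo}. Finally, discard the free and repeated summands of the completion of~$M$. This does not change the Morita class of the truncation.
\end{proof}

We transfer this to~$\cT$ by a versality argument of the kind used in~\cite{Sei}.

\begin{proposition}
\label{prop:local}
After a finite base change there is a generator~$M$ of~$\cT$ such that~$M_o$ generates~$\cT_o$, the dg algebra $T = \REnd(M)$ has cohomology only in even degrees, and~$\tau_{\le0}T$ is smooth over~$R$.
\end{proposition}

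\begin{proof}
Let~$\hat A$ be the degreewise $s$-adic completion of~$A[\beta^{-1}]$. The ideal~$J$ contains a power of~$s\beta$. So by Lemma~\ref{lem:crit} some~$s^k$ acts by zero on~$\cT$ and on~$\MF(\hat A,W)$. It follows that completion is fully faithful on~$\cT$. It also follows that a factorization~$E$ over~$\hat A$ is a summand of~$E/s^kE$, which is a finitely generated curved $A[\beta^{-1}]$-module. Thus $\cT \simeq \MF(\hat A,W)$, and the same holds after any finite base change.

Let~$N$ be the sum of the indecomposable objects of~$\prod\MF(f_i)$. The object $N \oplus N[1]$ of~$\cT_o$ has zero class in~$K_0$, so it is represented by an actual free factorization~$E_o$ over~$A_o[\beta^{-1}]$. Lift its matrices arbitrarily to an odd endomorphism~$d$ of a free $\hat A$-module~$E$. The algebra~$\End(E)$, with differential~$[d,-]$ and curvature $d^2 - W$, is a curved deformation over~$\hat R$ of the dg algebra $\Theta = \REnd(E_o) \simeq \REnd(N \oplus N[1])$. Its Maurer--Cartan elements divisible by~$s$ are the lifts of~$E_o$ to factorizations of~$W$.

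A tuple $\varphi = (\varphi_i)$ as in Lemma~\ref{lem:surface} defines another curved deformation of~$\Theta$. It is the constant family with fiber $\REnd(N \oplus N[1])$ and with curvature~$-\varphi\upsilon$. Its Maurer--Cartan elements divisible by~$s$ are the lifts of $N \oplus N[1]$ to factorizations of the $f_i + \varphi_i$.

By~\cite[\S6]{Dyc} the Hochschild cohomology of~$\Theta$ over~$\CC[\upsilon^{\pm1}]$ is $\prod\mathrm{Jac}(f_i)[\upsilon^{\pm1}]$, acting by multiplication. In particular it is even. The two-term resolution of the diagonal of~$\CC[\upsilon^{\pm1}]$ gives an exact sequence
\begin{equation*}
\HH^2(\Theta/\CC[\upsilon^{\pm1}]) \to \HH^2(\Theta/\CC) \to \HH^3(\Theta/\CC[\upsilon^{\pm1}]) = 0 .
\end{equation*}
Transfer both kinds of deformations to a minimal model of~$\Theta$. If two curved deformations agree modulo~$s^j$, their difference in order~$j$ is a Hochschild 2-cocycle. By the exact sequence it can be removed by a gauge transformation and a change of~$\varphi$, both of order~$j$. By induction, $\End(E)$ is homotopy equivalent as a curved $A_\infty$-algebra to the deformation defined by some~$\varphi$. Such an equivalence takes Maurer--Cartan elements to Maurer--Cartan elements and induces quasi-isomorphisms of the twisted algebras, also after an extension of~$\hat R$; see~\cite[Chapters~4 and~5]{FOOO} for transfer and invariance.

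Make a finite base change over which Lemma~\ref{lem:surface} provides a lift~$M'$ of~$N$. Then $M' \oplus M'[1]$ corresponds to a lift of~$E_o$ to~$\cT$ with the same endomorphism dg algebra. Let~$M$ be the summand of this lift corresponding to~$M'$. Then~$M_o$ generates~$\cT_o$, and $T \simeq \REnd(M')$ is 2-periodic. On~$H^1(T)$ the element~$s$ is both injective and nilpotent, so the odd cohomology vanishes. The algebra~$\tau_{\le0}T$ has $s$-torsion cohomology, so its smoothness over~$\hat R$ is the same as smoothness over~$R$. Finally, any $E \in \cT$ is a summand of~$E/s^kE$, which is generated by $M/sM$ because~$M_o$ generates~$\cT_o$. So~$M$ generates~$\cT$.
\end{proof}

From now on we assume that this base change has been made. Then~$\cC_o$ is generated by restrictions of objects of~$\cC$, because this holds for~$\cP_o$ and~$\cT_o$. So~$\cC_o$ and~$\cT_o$ are the central fibers of~$\cC$ and~$\cT$. Set
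\begin{equation*}
\cS = \Dperf(\tau_{\le0}T).
\end{equation*}
This category is smooth over~$R$ and vanishes over~$B^o$. Since $H^1(T) = 0$, truncation commutes with reduction modulo~$s$. Thus $\cS_o = \Dperf(\tau_{\le0}T_o)$, where $T_o = \REnd(M_o)$.

The bimodule automorphism~$\beta^{-1}$ of~$T$ has degree~$-2n$. It truncates to a bimodule endomorphism~$\theta$ of~$\tau_{\le0}T$, and inverting~$\theta$ gives back~$T$. Therefore $\cS \to \cT$ is a localization. Its kernel~$\cK$ is generated by the cone of~$\theta$.

\subsection{Gluing}
\label{ss:gluing}

We define
\begin{equation}
\label{eq:glue}
\cD = \cC \times_\cT \cS .
\end{equation}
This is analogous to gluing~$\PP^1$ from the affine lines with coordinates~$\beta$ and~$\theta = \beta^{-1}$.

We recall the Mayer--Vietoris properties of such a square. In the fiber product of the ind-completions, an object is compact if and only if both its components are. For any $E \in \cT$ the object $E \oplus E[1]$ lifts to both~$\cC$ and~$\cS$, and these lifts together with~$\cP$ and~$\cK$ are compact generators. By the Thomason--Neeman theorem~\cite{Nee}, the projections from~$\cD$ to~$\cC$ and~$\cS$ are localizations with kernels~$\cK$ and~$\cP$, and~$\cT$ is the quotient by both. All of this persists after tensoring with another $R$-linear category, since compactly generated categories are dualizable. In particular,
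\begin{equation*}
\cD_{B^o} \simeq \cC_{B^o}, \qquad \cD_o \simeq \cC_o \times_{\cT_o} \cS_o .
\end{equation*}

\begin{lemma}
\label{lem:c-smooth}
The category~$\cC$ is smooth over~$R$.
\end{lemma}

\begin{proof}
We show that~$\Delta$ lies in the subcategory~$\mathcal E$ generated by the image of~\eqref{eq:kunneth}. It contains all graded $A^e$-modules that are finite over~$R$ and killed by the potential. Let~$\bar A$ be the quotient of~$A/(s,J,W)$ by its nilradical. Since~$\cC_o$ is generated by restrictions from~$\cC$, the module $\bar A \otimes_\CC \bar A^\op$ is generated by cones of~$s$ on external products. So it lies in~$\mathcal E$. The cone of $\beta \otimes 1 - 1 \otimes \beta$ on this module differs from $Q = \bar A \otimes_{\CC[\beta]} \bar A^\op$ by a finite-dimensional module. Hence all twists of~$Q$ lie in~$\mathcal E$.

By Lemma~\ref{lem:gen}, the object~$\Delta$ is generated by finitely generated graded modules~$L$ killed by~$J$ and~$W$ on both sides and by $\beta \otimes 1 - 1 \otimes \beta$. The $\beta$-torsion modules of this kind are finite over~$R$. The graded module~$L[\beta^{-1}]$ has finite length, and its simple factors are $Q[\beta^{-1}]$-modules. The algebra~$\bar A[\beta^{-1}]$ is graded semisimple and finite over~$\CC[\beta^{\pm1}]$, hence separable over it. So~$Q[\beta^{-1}]$ is graded semisimple, and each simple factor is a summand of one of its twists. Thus~$L$ is generated by twists of~$Q$ and by modules finite over~$R$.
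\end{proof}

\begin{proposition}
\label{prop:sp}
The category~$\cD$ is smooth and proper over~$R$.
\end{proposition}

\begin{proof}
There is a triangle $\RHom_\cD \to \RHom_\cC \oplus \RHom_\cS \to \RHom_\cT$. The cohomology of the last two terms is finite over~$R$ in each degree. The complex~$\RHom_\cC$ is bounded below, and it maps isomorphically to~$\RHom_\cT$ in high degrees, as its cohomology is finite over~$R[\beta]$. The complex~$\RHom_\cS$ is bounded above and maps isomorphically to~$\RHom_\cT$ in low degrees, as this holds for the generator. So~$\RHom_\cD$ has finitely generated total cohomology, and~$\cD$ is proper.

By the Mayer--Vietoris property in each variable, the diagonal bimodule of~$\cD$ is perfect if its localizations to
\begin{equation*}
\cC \otimes_R \cC^\op, \qquad \cS \otimes_R \cS^\op, \qquad \cC \otimes_R \cS^\op, \qquad \cS \otimes_R \cC^\op
\end{equation*}
are perfect. The first two are the diagonals of the smooth categories~$\cC$ and~$\cS$. The last two are restrictions of the diagonal~$\Delta_\cT$. By symmetry we only consider $\cC \otimes_R \cS^\op$.

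The category~$\cT$ is smooth, being a localization of~$\cS$. So $\Delta_\cT \oplus \Delta_\cT[1]$ is the localization of some perfect $\cC \otimes_R \cS^\op$-module~$F$. Consider the natural transformation $\gamma = \beta \otimes \theta$ of degree zero, and the perfect module $F' = \Cone(1 - \gamma \colon F \to F)$. On the cohomology of~$F'$ we have $(1-\gamma)^2 = 0$. Hence the commuting operators $\beta \otimes 1$ and $1 \otimes \theta$ are both invertible there, and~$F'$ coincides with its own localization. That localization is the cone of $1 - \gamma$ on $\Delta_\cT \oplus \Delta_\cT[1]$. But~$\gamma$ acts on~$\Delta_\cT$ as $\beta\beta^{-1} = 1$. So~$\Delta_\cT$ is a summand of~$F'$.
\end{proof}

\subsection{The Serre functor}
\label{ss:serre}

The next proposition completes the proof of Theorem~\ref{thm:resolution}.

\begin{proposition}
The Serre functor of~$\cD_o$ is isomorphic to~$[2]$.
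\end{proposition}

\begin{proof}
We drop the subscript~$o$. We write $\cD$, $\cC$, $\cS$, $\cT$ also for the morphism complexes of these categories, viewed as $\cD$-bimodules. Put
\begin{equation*}
\sP = \Fib(\cC \to \cT) = \Fib(\cD \to \cS),
\qquad
\sQ = \Fib(\cS \to \cT) = \Fib(\cD \to \cC).
\end{equation*}
Since~$\beta$ vanishes on~$\Sigma$ only at the origin, $\sP = \mathrm{R}\Gamma_0\,\cC$. Lemma~\ref{lem:dual} gives a functional~$\tau$ on the second cohomology of the Hochschild chain complex with coefficients in~$\sP$. It induces an isomorphism of bimodules $\cC \cong \sP^\vee[-2]$.

Let $\partial \colon \cT \to \sP[1]$ be the connecting morphism. We claim that the cyclic pairing
\begin{equation}
\label{eq:t-pairing}
H^j(\cT) \otimes H^{1-j}(\cT) \to \CC, \qquad (g,h) \mapsto \tau\partial(gh)
\end{equation}
is perfect. For fixed objects and $j \gg 0$ we have $H^j(\cT) = H^j(\cC)$ and $\partial \colon H^{1-j}(\cT) \cong H^{2-j}(\sP)$, so this is Lemma~\ref{lem:dual}. The other degrees follow because~$\beta$ is central and invertible on~$\cT$.

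Since $\cD \to \cS$ is a localization, there is a triangle of Hochschild chain complexes
\begin{equation*}
\HH(\cD,\sP) \to \HH(\cD) \to \HH(\cS).
\end{equation*}
The last term is the Hochschild complex of~$\tau_{\le0}T$, so it has no cohomology in positive degrees. Hence~$\tau$ extends to a functional on~$H^2(\HH(\cD))$. Equivalently, it extends to a bimodule morphism $\cD \to \cD^\vee[-2]$, which fits into a morphism of triangles
\begin{equation*}
\begin{array}{ccccc}
\sQ & \longrightarrow & \cD & \longrightarrow & \cC\\
\downarrow && \downarrow && \downarrow\\
\cS^\vee[-2] & \longrightarrow & \cD^\vee[-2] & \longrightarrow & \sP^\vee[-2].
\end{array}
\end{equation*}
The right arrow is an isomorphism, so it is enough to prove the same for the left one.

The left arrow is a morphism of $\cS$-bimodules and can be tested on the generator~$M$. There $\cS = \tau_{\le0}T$ and $\sQ = (\tau_{\ge1}T)[-1]$. The pairing between them is composition followed by the functional $H^2(\sQ) \to H^2(\cD) \to \CC$; to evaluate this we regard~$M$ as a summand of the image of an object of~$\cD$. The two composites $\cT[-1] \to \sQ \to \cD$ and $\cT[-1] \to \sP \to \cD$ agree up to sign. So our pairing is, up to sign, the pairing~\eqref{eq:t-pairing} for $j \ge 1$, and it is perfect. Thus $\cD^\vee \cong \cD[2]$.
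\end{proof}

\section{Application to cubic fourfolds}
\label{sec:periods}

In this section we show that every degeneration with finite monodromy is described by a model to which Theorem~\ref{thm:resolution} applies.

\subsection{K3 surfaces of degree two}

Let~$\mathbf A$ be the variety of complex parameters $u = (t,\ell,G)$. It is smooth of dimension $1 + 7 + 84 = 92$. Write $\ell = \langle a,q \rangle + \alpha\xi$ and $G(0,\xi) = \kappa\xi^3$. For $t = 0$ set
\begin{equation*}
S_u = \{\ell(xx^T,\xi) = 0,\ y^2 + G(xx^T,\xi) = 0\} \subset \PP(1,1,1,2,3).
\end{equation*}
We call~$u$ a {\sf K3 parameter} if $t = 0$, the surface~$S_u$ has at most ADE singularities, and either $\alpha \ne 0$, or else $\alpha = 0$, $\det(q) \ne 0$ and $\kappa \ne 0$. These form an open subset of the divisor $\{t = 0\}$. For every K3 surface~$S$ with a nef line bundle~$L$ of degree~2, the surface $\Proj\bigoplus H^0(S,L^k)$ is of this form~\cite{May,Sha}. The case $\alpha \ne 0$ gives the double planes, and $\alpha = 0$ gives the unigonal surfaces.

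\begin{lemma}
\label{lem:simple}
The Clifford model of a K3 parameter has simple singularities.
\end{lemma}

\begin{proof}
By Proposition~\ref{prop:zero} the cone~$\Sigma$ is the image in~$\Spec(P)$ of the critical locus of $W'_u = y^2 + G + \eta\ell$. We will see that it has finitely many orbits. The quotient category is then the product of the subcategories supported on the nonzero orbits, and each factor can be computed on a formal neighborhood of its orbit, as in~\cite{O11}.

Suppose $x \ne 0$ on the orbit, and pass to a slice $x_i = 1$. There~$\ell$ is a local coordinate along $\ell = 0$. Kn\"orrer periodicity in~$\ell$ and~$\eta$ leaves the equation of~$S_u$. So these orbits correspond to the singular points of~$S_u$ with $x \ne 0$, and they contribute the corresponding ADE categories.

For $x = 0$ the potential restricts to $y^2 + \kappa\xi^3 + \alpha\xi\eta$. If $\alpha \ne 0$ there are no nonzero critical points. If $\alpha = 0$ there is one orbit, the $\eta$-axis, and we study it in the Clifford model. On this orbit $b = -\eta q$ is invertible. So nearby~$A$ is Azumaya over the \'etale double cover of~$\Spec(Z)$ defined by~$w$. The group~$\CC^\times$ acts freely on the cover, since~$b$ and~$w$ have degrees~2 and~3, and the preimage of the axis is a single orbit. The Azumaya algebra splits on the formal slice $\eta = 1$, which has coordinates $(a,b,\xi)$. Write $G = \kappa\xi^3 + \langle a,g(a,\xi) \rangle$. On the slice
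\begin{equation*}
W_u = \langle a, b + q + g \rangle + \kappa\xi^3 .
\end{equation*}
Taking $b + q + g$ as new coordinates and applying Kn\"orrer periodicity, we get the category of type~$\mathrm{A}_2$.
\end{proof}

\subsection{Periods}

The period space~$\fC$ is a normal quasiprojective variety of dimension~20 with finite quotient singularities. We use the following known results.
\begin{itemize}
\item[(P1)]
Cubic fourfolds with at most ADE singularities are GIT stable, and the period map identifies their moduli space with~$\fC \setminus \fC_2$. The smooth ones correspond to $\fC \setminus (\fC_2 \cup \fC_6)$. See~\cite{Voi}, \cite[Theorems~1.1 and~1.2]{Laz} and~\cite{Loo}.
\item[(P2)]
The period space of K3 surfaces of degree~2 maps finitely onto~$\fC_2$. For general~$G$ the limit Hodge structure of $\det(a) = t^2G$ at $t = 0$ is pure, and its period is the image of the period of~$S_G$. The embedding of~$H^2(S_G)_{\mathrm{prim}}$ into the limit is induced by the rulings of the exceptional divisor of the blowup of the total space along the Veronese surface, which is a quadric surface bundle over~$\PP^2$. See~\cite[\S4.4]{Has}.
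\end{itemize}
The periods of the cubics~$X_u$ define a dominant rational map $p \colon \mathbf A \dashrightarrow \fC$. The next lemma is a variant, adapted to our parameters, of the analysis of the period map near~$\fC_2$ in~\cite{Laz,Loo}.

\begin{lemma}
\label{lem:regular}
The map~$p$ is regular at every K3 parameter~$u$, and~$p(u)$ is the image of the period of~$S_u$.
\end{lemma}

\begin{proof}
Consider the generators
\begin{equation*}
\Omega_u = t^{-3}\Res\frac{\iota(da\,d\xi)}{\ell \cdot (G - t^{-2}\det a)^2},
\qquad
\omega_u = \Res\frac{\iota(dx\,d\xi\,dy)}{\ell \cdot (y^2 + G)}
\end{equation*}
of~$H^{3,1}(X_u)$ for smooth~$X_u$, and of the canonical sheaf of~$S_u$ for a K3 parameter. Here~$\iota$ is contraction with the Euler vector field. We first compute the limit of~$\Omega_u$ as $t \to 0$ for general~$(\ell,G)$.

In the chart $a_{11} = 1$ write $a = xx^T + ta'$, where $x = (1,x_2,x_3)$ and~$a'$ is a symmetric matrix supported in the lower right $2 \times 2$ block. This is a chart of the blowup in~(P2). Then $\det(a) = t^2\det(a')$, where~$a'$ is regarded as a $2 \times 2$ matrix, and $da = t^3\,dx_2\,dx_3\,da'$. Therefore
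\begin{equation*}
\Omega_u = \Res\frac{dx_2\,dx_3\,da'\,d\xi}{\ell \cdot (G - \det a')^2},
\end{equation*}
and this expression is regular at $t = 0$. After elimination of~$\xi$, the fiber at $t = 0$ is the family of affine quadrics $\det(a') = g(x)$, where~$g$ is the branch sextic. The period of $\Res\, da'/(g - \det a')^2$ over the vanishing sphere of such a quadric is a nonzero constant times~$g^{-1/2}$.

A 2-cycle~$\sigma$ in the complement of the ramification curve of~$S_u$ sweeps out a 4-cycle of vanishing spheres, which persists for small~$t$. The period of~$\Omega_u$ over this 4-cycle tends to a fixed nonzero multiple of~$\int_\sigma\omega_u$. Such cycles~$\sigma$ span the primitive homology of~$S_u$, and the class of the vanishing sphere is the difference of the two rulings. So by~(P2) the class~$\Omega_u$ tends to~$c\,\omega_u$ for a universal constant $c \ne 0$, defined up to sign.

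Let~$h$ be a holomorphic automorphic form of even weight on~$\fC$, viewed as a homogeneous function on the cone over the period domain. The function~$h(\Omega_u)$ is holomorphic where $t \ne 0$ and~$X_u$ is smooth. It extends over a general point of $\{t = 0\}$ by the computation above. It also extends over the locus of one-nodal cubics, where the periods of~$\Omega_u$ stay bounded; the vanishing period is of the order of the square root of the smoothing parameter. The remaining locus has codimension at least~2, so~$h(\Omega_u)$ extends holomorphically to~$\mathbf A$.

The extension equals~$h(c\,\omega_u)$ at a general K3 parameter. By continuity of periods of K3 surfaces with ADE singularities, it does so at all K3 parameters. Automorphic forms of a suitable weight embed~$\fC$ into a projective space, and in particular have no common zero. The lemma follows.
\end{proof}

\begin{proposition}
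\label{prop:lift}
Let $X \to B^o$ be a family of smooth cubic fourfolds whose periods converge at~$o$ to a point of~$\fC_2$. After a finite base change there is a morphism $u \colon B \to \mathbf A$ such that~$u(o)$ is a K3 parameter, $t$ is invertible on~$B^o$, and $X \cong X_u$ over~$B^o$.
\end{proposition}

\begin{proof}
By surjectivity of the period map for K3 surfaces, (P2) and Lemma~\ref{lem:regular}, the limit period is~$p(u_0)$ for some K3 parameter~$u_0$. We work in a neighborhood of~$u_0$ where~$p$ is regular. The divisor~$\fC_2$ is $\mathbb Q$-Cartier, so $p^{-1}(\fC_2)$ has pure codimension one. A general point of any divisor other than $\{t = 0\}$ corresponds to a smooth or one-nodal cubic. By~(P1) we conclude that $p^{-1}(\fC_2) = \{t = 0\}$ near~$u_0$. By the Torelli theorem for K3 surfaces, the fiber of~$p$ through~$u_0$ therefore parametrizes finitely many polarized surfaces~$(S,L)$.

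To present one such surface as~$S_u$ we make the following choices: a basis~$x$ of~$H^0(L)$, which gives 9 parameters; an element $\xi \in H^0(L^2)$, 6 parameters; a generator~$y$ of the line in~$H^0(L^3)$ anti-invariant under the covering involution, 1 parameter; the relation~$\ell$, 1 parameter; and a preimage~$G$ of~$-y^2$ under the surjection from cubic forms onto the invariant part of~$H^0(L^6)$, which gives $84 - 28 = 56$ parameters. Weighted rescaling of $(x,\xi,y)$ does not change~$u$. So the fiber has dimension at most $73 - 1 = 72 = \dim\mathbf A - \dim\fC$.

Thus~$p$ is equidimensional at~$u_0$. Since~$\fC$ is normal, $p$ is universally open at~$u_0$ by Chevalley's criterion. Hence $\mathbf A \times_\fC B$ contains an irreducible curve through~$(u_0,o)$ that dominates~$B$. Replace~$B$ by the normalization of this curve. We get $u \colon B \to \mathbf A$ such that $p \circ u$ is the period map of~$X$.

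Over~$B^o$ this map avoids~$\fC_2$, so~$t$ is invertible there. It also avoids~$\fC_6$. The locus of singular~$X_u$ lies in the closure of the one-nodal locus and so maps to~$\fC_6$. Hence~$X_u$ is smooth over~$B^o$. By~(P1) the families~$X$ and~$X_u$ are fiberwise isomorphic, so they become isomorphic after another finite base change.
\end{proof}

\subsection{The criterion}

We can now prove the main result.

\begin{proof}[Proof of Theorem~\textup{\ref{thm:main}}]
(i) $\Rightarrow$ (iii).
By Griffiths' extension theorem the periods converge at~$o$ to a point of~$\fC$. Suppose this point is not in~$\fC_2$. By~(P1), after a finite base change~$X$ extends to a family of cubics whose central fiber has at most ADE singularities. Let~$(A,W)$ be the model given by its equation. By Example~\ref{ex:ade} it satisfies the assumptions of Theorem~\ref{thm:resolution}, and $\MF(A,W)_{B^o} \simeq \cA_X$ by Orlov's theorem.

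If the limit is in~$\fC_2$, let~$(A,W)$ be the Clifford model of the parameter given by Proposition~\ref{prop:lift}. It has the same two properties by Proposition~\ref{prop:legendre} and Lemma~\ref{lem:simple}.

In both cases Theorem~\ref{thm:resolution} provides, after a finite base change, a smooth extension~$\cD$ whose central fiber has Serre functor~$[2]$. The Hochschild homology of a smooth and proper family in characteristic zero is locally free and commutes with base change~\cite[Theorem~3.5]{Per}. So~$\cD_o$ has the Hochschild homology of a K3 surface, and it is a K3 category.

(iii) $\Rightarrow$ (ii) is trivial.

(ii) $\Rightarrow$ (i).
The periodic cyclic homology of a smooth extension is a vector bundle on~$B$ with a Gauss--Manin connection. This construction is functorial, and for a smooth projective family it gives de Rham cohomology with the usual connection; see~\cite{PVV}. Over~$B^o$ the even de Rham cohomology of~$X$ is thus the direct sum of a connection that extends over~$o$ without poles and three trivial connections, which come from $\cO$, $\cO(1)$, $\cO(2)$. So the monodromy becomes trivial after the finite base change.
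\end{proof}

\begin{thebibliography}{FOOO09}

\bibitem[BFK14]{BFK}
M.~Ballard, D.~Favero, and L.~Katzarkov.
A category of kernels for equivariant factorizations and its implications for Hodge theory.
{\em Publ. Math. IH\'ES}, 120:1--111, 2014.

\bibitem[Boo21]{Boo}
M.~Booth.
Singularity categories via the derived quotient.
{\em Adv. Math.}, 381:107631, 2021.

\bibitem[Bri71]{Bri}
E.~Brieskorn.
Singular elements of semi-simple algebraic groups.
In {\em Actes du Congr\`es International des Math\'ematiciens (Nice, 1970), Tome 2}, pages 279--284, 1971.

\bibitem[BS15]{BS}
J.~Burke and G.~Stevenson.
The derived category of a graded Gorenstein ring.
In {\em Commutative algebra and noncommutative algebraic geometry, II}, MSRI Publ. 68, 2015.

\bibitem[Dyc11]{Dyc}
T.~Dyckerhoff.
Compact generators in categories of matrix factorizations.
{\em Duke Math. J.}, 159:223--274, 2011.

\bibitem[EKP02]{EKP}
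P.~Etingof, D.~Kazhdan, and A.~Polishchuk.
When is the Fourier transform of an elementary function elementary?
{\em Selecta Math.}, 8:27--66, 2002.

\bibitem[Fie24]{Fie}
C.~Fietz.
Categorical resolutions of $A_2$ singularities.
Preprint, 2024.

\bibitem[FOOO09]{FOOO}
K.~Fukaya, Y.-G. Oh, H.~Ohta, and K.~Ono.
{\em Lagrangian intersection Floer theory: anomaly and obstruction. Part I}.
AMS/IP Stud. Adv. Math. 46, 2009.

\bibitem[GZ26]{GZ}
H.~Guo and R.~Zhang.
Derived Torelli for Kuznetsov components of cubic fourfolds.
arXiv:2611.01716, 2026.

\bibitem[Has00]{Has}
B.~Hassett.
Special cubic fourfolds.
{\em Compositio Math.}, 120:1--23, 2000.

\bibitem[Hor13]{Hor}
K.~Hori.
Duality in two-dimensional $(2,2)$ supersymmetric non-Abelian gauge theories.
{\em J. High Energy Phys.}, (10):121, 2013.

\bibitem[KS24]{KS}
A.~Kuznetsov and E.~Shinder.
Categorical absorptions of singularities and degenerations.
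{\em \'Epijournal G\'eom. Alg\'ebrique}, special volume in honour of C.~Voisin, 2024.

\bibitem[Kul77]{Kul}
V.~Kulikov.
Degenerations of K3 surfaces and Enriques surfaces.
{\em Math. USSR Izv.}, 11:957--989, 1977.

\bibitem[Kuz10]{K10}
A.~Kuznetsov.
Derived categories of cubic fourfolds.
In {\em Cohomological and geometric approaches to rationality problems}, Progr. Math. 282, pages 219--243, 2010.

\bibitem[Kuz22]{K22}
A.~Kuznetsov.
Simultaneous categorical resolutions.
{\em Math. Z.}, 300:3551--3576, 2022.

\bibitem[KY16]{KY}
M.~Kalck and D.~Yang.
Relative singularity categories I: Auslander resolutions.
{\em Adv. Math.}, 301:973--1021, 2016.

\bibitem[Laz10]{Laz}
R.~Laza.
The moduli space of cubic fourfolds via the period map.
{\em Ann. of Math.}, 172:673--711, 2010.

\bibitem[Loo09]{Loo}
E.~Looijenga.
The period map for cubic fourfolds.
{\em Invent. Math.}, 177:213--233, 2009.

\bibitem[May72]{May}
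A.~Mayer.
Families of K-3 surfaces.
{\em Nagoya Math. J.}, 48:1--17, 1972.

\bibitem[MM15]{MM}
E.~Markman and S.~Mehrotra.
Integral transforms and deformations of K3 surfaces.
arXiv:1507.03108, 2015.

\bibitem[Nee92]{Nee}
A.~Neeman.
The connection between the $K$-theory localization theorem of Thomason, Trobaugh and Yao and the smashing subcategories of Bousfield and Ravenel.
{\em Ann. Sci. \'Ecole Norm. Sup.}, 25:547--566, 1992.

\bibitem[Orl09]{O09}
D.~Orlov.
Derived categories of coherent sheaves and triangulated categories of singularities.
In {\em Algebra, arithmetic, and geometry, II}, Progr. Math. 270, pages 503--531, 2009.

\bibitem[Orl11]{O11}
D.~Orlov.
Formal completions and idempotent completions of triangulated categories of singularities.
{\em Adv. Math.}, 226:206--217, 2011.

\bibitem[Per22]{Per}
A.~Perry.
The integral Hodge conjecture for two-dimensional Calabi--Yau categories.
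{\em Compos. Math.}, 158:287--333, 2022.

\bibitem[Pos11]{Pos}
L.~Positselski.
Two kinds of derived categories, Koszul duality, and comodule-contramodule correspondence.
{\em Mem. Amer. Math. Soc.}, 212(996), 2011.

\bibitem[PP81]{PP}
U.~Persson and H.~Pinkham.
Degeneration of surfaces with trivial canonical bundle.
{\em Ann. of Math.}, 113:45--66, 1981.

\bibitem[PVV18]{PVV}
A.~Petrov, D.~Vaintrob, and V.~Vologodsky.
The Gauss--Manin connection on the periodic cyclic homology.
{\em Selecta Math.}, 24:531--561, 2018.

\bibitem[Sei15]{Sei}
P.~Seidel.
Homological mirror symmetry for the quartic surface.
{\em Mem. Amer. Math. Soc.}, 236(1116), 2015.

\bibitem[Sha80]{Sha}
J.~Shah.
A complete moduli space for K3 surfaces of degree 2.
{\em Ann. of Math.}, 112:485--510, 1980.

\bibitem[Slo80]{Slo}
P.~Slodowy.
{\em Simple singularities and simple algebraic groups}.
Lecture Notes in Math. 815, 1980.

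\bibitem[VdB04]{VdB}
M.~Van den Bergh.
Three-dimensional flops and noncommutative rings.
{\em Duke Math. J.}, 122:423--455, 2004.

\bibitem[Voi86]{Voi}
C.~Voisin.
Th\'eor\`eme de Torelli pour les cubiques de~$\PP^5$.
{\em Invent. Math.}, 86:577--601, 1986.

\end{thebibliography}
\end{document}
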